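# Non-uniqueness and renormalization for weak solutions of the Vlasov–Maxwell systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that DiPerna–Lions solutions of the classical Vlasov–Maxwell system on $\mathbb R^3$ need be neither unique nor renormalized. A smooth compactly supported density and a small Hölder continuous field can produce a continuum of solutions, each of which produces entropy without collisions. The construction realizes, with actual Maxwell waves, the idea of Flandoli and Luo that small-scale field fluctuations act as collisions. In contrast, we prove that every bounded finite-energy weak solution of the relativistic system is renormalized.

## 1. Introduction

Consider, for $x,v\in\mathbb R^3$,
$$
\begin{gathered}
\partial_tf+\hat v\cdot\nabla_xf+(E+\hat v\times B)\cdot\nabla_vf=0,\\
\partial_tE=\operatorname{curl}B-J,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\rho,\quad\operatorname{div}B=0,
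\end{gathered}\tag{1.1}
$$
where $\rho=\int f\,dv$, $J=\int\hat vf\,dv$ and $\hat v=\nabla\gamma(v)$. The system is *classical* if $\gamma=|v|^2/2$ and *relativistic* if $\gamma=\sqrt{1+|v|^2}$.

A *weak solution* is a distributional solution, weakly continuous in time in $L^2$, such that $0\le f\in L^\infty$, $(1+\gamma)f\in L^1$ and $E,B\in L^2$, locally uniformly in $t\ge0$. It is a *DiPerna–Lions solution* if the energy $\int\gamma f+\frac12\int(|E|^2+|B|^2)$ and the norms $\|f(t)\|_p$, $1\le p\le\infty$, never exceed their initial values. Such solutions exist globally for all data in this class that satisfy the divergence constraints [DL, R]. A solution is *renormalized* if $\beta(f)$ solves the Vlasov equation for every $\beta\in C^1$.

### Previous results

Uniqueness and renormalization were left open in [DL].

* Eyink [E] proposed that weak solutions may produce entropy anomalously, and derived necessary conditions.
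* Bardos, Besse and Nguyen [BBN] proved renormalization if $f\in L^\infty_tW^{\alpha,p}$ and $E,B\in L^\infty_tW^{\alpha',q}$, with $1/p+1/q\le1$ and $\alpha\alpha'+\alpha'+3\alpha>1$. Tran and Nguyen [TN] reached the endpoint. General weak solutions do not have this regularity.
* Jabin and Masmoudi [JM] constructed a unique flow for relativistic particles in a rough *vacuum* field.
* Bounded solutions of Vlasov–Poisson are renormalized [ACF]. See [BM] for quasi-static relativistic models.
* Huang, Wu and Xiong [HWX] recently proved non-uniqueness for Vlasov–Poisson. Their solutions are renormalized and require unbounded velocities. Iacobelli [I] treated a forced one-dimensional equation.

To our knowledge, neither a counterexample nor an unconditional renormalization theorem was known for (1.1).

### New results

**Theorem 1 (classical system).** *There are data $0\le f_0\in C_c^\infty(\mathbb R^6)$ and $E_0,B_0\in L^2\cap C^{1/1000}(\mathbb R^3)$, with $\|f_0\|_{C^1}+\|(E_0,B_0)\|_{L^2\cap L^\infty}$ arbitrarily small, a time $T>0$, and a continuum of global DiPerna–Lions solutions with these data and pairwise distinct $f(T)$. Each has the following properties.*

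1. *On $[0,T]$, $f$ has compact support, and mass and energy are conserved.*
2. *$\|f(t)\|_p<\|f_0\|_p$ for all $t>0$ and $1<p<\infty$. Also $\int f(t)\log f(t)<\int f_0\log f_0$ for $0<t\le T$.*
3. *$f$ is not renormalized on any interval $(0,t)$.*

**Theorem 2 (relativistic system).** *Every weak solution is renormalized. Moreover, $\int\beta(f(t))=\int\beta(f_0)$ for all $t$ and all Borel $\beta\ge0$ with $\beta(0)=0$.*

This decides renormalization for bounded solutions of both systems, and uniqueness for the classical one. Theorem 1 uses particles faster than the waves, which only the classical model allows. Uniqueness for the relativistic system is not decided here.

### The idea

Flandoli and Luo [FL] show that small-scale field fluctuations, acting as many random velocity kicks, turn conservative Vlasov dynamics into dissipative dynamics in a limit. Their field is an external white noise. We obtain the kicks from a deterministic finite-energy Maxwell field.

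A wave with direction $n_j$ kicks a particle when it crosses the resonance $n_j\cdot v=1$. We arrange infinitely many crossings in finite time, with each kick randomizing the phase of the next (Section 4). Collisions confined to a vanishing velocity interval then have a non-vanishing effect (Section 6). The field radiated by the particles is controlled in Sections 3 and 5.

Finite-time cascades for passive scalars go back to Aizenman [A] and Depauw [D]; see also [DEIJ, CCS]. Here the density is active and the field solves Maxwell's equations.

## 2. Set-up for Theorem 1

### Axial symmetry

Use the cylindrical frame $e_1=e_r$, $e_2=e_z$, $e_3=e_1\times e_2$. Write $y=(r,x_3)$, $v=\sum w_ie_i$ and $\bar w=(w_1,w_2)$. Let $U=(E,B)$ be expressed in this frame, and put $\mathsf F(w)U=E+w\times B$. For axisymmetric fields,
$$\operatorname{curl}B=(\partial_2B_3,\,-\partial_1B_3-B_3/r,\,\partial_1B_2-\partial_2B_1).$$
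The evolution equations in (1.1) become
$$
Lf:=\partial_tf+\bar w\cdot\nabla_yf+\mathbf g\cdot\nabla_wf=0,\qquad
\partial_tU=(\mathcal A+r^{-1}\mathcal C)U-(J,0).\tag{2.1}
$$
Here $\mathbf g=\Gamma+\mathsf F(w)U$ with $\Gamma=r^{-1}(w_3^2,0,-w_1w_3)$, $\mathcal A$ is the flat Maxwell operator on $\mathbb R^2$, and $\mathcal C$ is a constant matrix. The characteristics $(Y,V)$ of $L$ preserve $d\mathfrak m=2\pi r\,dy\,dw$.

Fix $s=10^{-3}$, $\eta=10^{-5}$, $d=10^{-3}$ and $y^0=(1,0)$. Let $K_n^\pm\subset\mathbb R^5$ be the closed ball of radius $nd$ about $(y^0,(1,\pm1,1))$, and let $K_n=K_n^+\cup K_n^-$. On $K_8$ we have $|\Gamma_1-1|\le0.03$ and $|\bar w|\ge1.4$.

We will choose, in this order, $T\le1/20$, $\delta$ and $\varepsilon$ small, and $j_0$ large. Implicit constants are independent of these choices and of the truncation index $N\ge j_0$ used below.

Let $f_0$ be $\varepsilon$ times a fixed smooth function supported in $K_5$, with
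$$0\le f_0\le4\varepsilon,\qquad f_0=\varepsilon(2+w_1)\text{ on }K_4^+,\qquad f_0=\varepsilon\text{ on }K_4^-.$$
Let $U^c=(\nabla\Delta^{-1}\rho_0,0)$ be its Coulomb field. This is a stationary solution of the source-free evolution equations.

### The waves

Set
$$k_j=e^{j^3},\qquad\kappa_j=k_j^{-1/2-s},\qquad\tau_j=\frac{j^4}{k_j\kappa_{j+1}},$$
$$n_j=(\cos\tau_j,\sin\tau_j),\qquad\theta_j=k_j(n_j\cdot y-t).$$
For $j\ge j_0$, with $o(1)$ referring to $j\to\infty$,
$$
k_j^{-\frac12+s}\le\tau_j\le k_j^{-\frac12+s+o(1)},\qquad
\frac{\kappa_{j+1}}{\kappa_j}+\frac{\tau_{j+1}}{\tau_j}\le e^{-1.4j^2},\qquad k_j\kappa_j\tau_j=e^{O(j^2)}.\tag{2.2}
$$
We also require $\sum_{j\ge j_0}k_j^{-s}\le\varepsilon$ and $40\tau_{j_0}\le T$.

Take $\chi\in C_c^\infty(B(y^0,\frac14))$ equal to $1$ on $B(y^0,\frac18)$, and define
$$A_j=k_j^{-1-s}r^{-1/2}\chi(y-tn_j)\sin\theta_j\,e_3,\qquad W_j=(-\partial_tA_j,\operatorname{curl}A_j).$$
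Both components of $W_j$ are divergence-free in $\mathbb R^3$. A direct computation gives $\partial_tW_j=(\mathcal A+r^{-1}\mathcal C)W_j+(R_j,0)$, where
$$R_j=k_j^{-1-s}r^{-1/2}\Big[\Big((n_j^\perp\cdot\nabla)^2-\tfrac3{4r^2}\Big)\chi(y-tn_j)\Big]\sin\theta_j\,e_3 .$$
In particular $\|R_j\|_{C^1}\lesssim k_j^{-s}$. On $[0,T]\times K_8$, up to an error $O(k_j^{-s})$ in $C^1$, the force $\mathsf F(w)W_j$ equals
$$F_j=k_j^{-s}r^{-1/2}\cos\theta_j\,\big(w_3n_j,\ 1-n_j\cdot\bar w\big).$$

We use fields $U=U^c+\sum_{j=j_0}^NW_j+G$. On $[0,T]\times K_8$ they give
$$\mathbf g=S+F^W+\mathsf F(w)G,\qquad F^W=\sum_{j=j_0}^NF_j,\qquad\|S-\Gamma\|_{C^1}+\|F^W\|_\infty\lesssim\varepsilon.\tag{2.3}$$
The lacunary sum $F^W$ is uniformly $C^s$ in $(t,y)$ and uniformly Lipschitz in $w$.

### The class of radiated fields

We use the second dyadic decomposition [SSS]. Let $P_\lambda$, $\lambda=1,2,4,\dots$, be radial Littlewood–Paley projections on $\mathbb R^2$. For $\lambda\ge2$, split $P_\lambda=\sum_\nu P_{\lambda\nu}$ smoothly in angle, over $\lceil100\lambda^{1/2}\rceil$ equally spaced unit vectors $\nu$.

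A *sector symbol* is a function $m$ supported where $|\xi|\sim\lambda$ and $\angle(\xi,\nu)\le\frac12\lambda^{-1/2}$, such that
$$|(\nu\cdot\nabla)^a(\nu^\perp\cdot\nabla)^bm|\lesssim_{a,b}\lambda^{-a-b/2}.$$
Its kernel is bounded by a multiple of
$$\lambda^{3/2}\big(1+\lambda|\nu\cdot y|+\lambda^{1/2}|\nu^\perp\cdot y|\big)^{-3},\tag{2.4}$$
so $m(D)$ is bounded on $L^\infty$. Sector symbols are stable under multiplication by smooth $0$-homogeneous functions and by
$$(\nu\cdot\xi/\lambda)^{\pm1},\qquad\lambda^{-1/2}\nu^\perp\cdot\xi,\qquad|\xi|-\nu\cdot\xi,\qquad e^{\mathrm it(|\xi|-\nu\cdot\xi)}\quad(|t|\le1).$$
We have $\mathcal A=-\mathrm i\sum_{\iota\in\{0,\pm1\}}\iota|D|\Pi_\iota$, where the $\Pi_\iota$ are smooth $0$-homogeneous projections with sum $1$.

Define
$$\|G\|_X=\max\Big(\|P_1G\|_\infty,\ \sup_{\lambda,\nu}\lambda^{1/2-\eta}\|P_{\lambda\nu}G\|_\infty\Big),$$
and let $\|G\|_{X_0}$ be the same expression without the weight. Let $\mathcal B_N$ be the set of bounded continuous $G:[0,T]\times\mathbb R^2\to\mathbb R^6$ with spatial spectrum in $\{|\xi|\le2^{N+1}\}$ and
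$$\|G\|_{L^\infty_tX}\le\delta,\qquad\|(\partial_t-\mathcal A)G\|_{L^\infty_tX_0}\le\delta.$$
This set is convex. By Bernstein's inequality and Arzelà–Ascoli, it is compact for locally uniform convergence.

In Sections 3–5, $G\in\mathcal B_N$ is arbitrary and $G_\lambda=P_\lambda G$. All estimates are uniform in $G$.

## 3. Motion in the radiated field

Summing over sectors gives
$$|G_\lambda|\lesssim\delta\lambda^\eta,\qquad|\nabla_{t,y}G_\lambda|\lesssim\delta\lambda^{1+\eta}.\tag{3.1}$$
This does not bound $G$ uniformly in $N$. The next three lemmas replace such a bound.

**Lemma 3.** *If $\mathcal D$ is a disc of radius $1/\lambda$ and $\mu\ge\lambda$, then at every time*
$$\frac1{|\mathcal D|}\int_{\mathcal D}|G_\mu|^2\lesssim\delta^2\mu^{2\eta}\Big(\mu^{-1/2}+\frac\lambda\mu\Big),\qquad\frac1{|\mathcal D|}\int_{\mathcal D}|G|\lesssim\delta\lambda^\eta.$$

*Proof.* Multiply $G_\mu$ by a Schwartz function adapted to $\mathcal D$, at least $1$ on $\mathcal D$, with spectrum in $|\xi|\le\lambda/10$. There are $O(\mu^{1/2})$ sector pieces, each of size $O(\delta\mu^{-1/2+\eta})$. After the multiplication, their spectra have overlap $O(1+\lambda\mu^{-1/2})$. Plancherel's theorem gives the first bound. For the second, sum its square root over $\mu\ge\lambda$ and use (3.1) for $\mu<\lambda$. ∎

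**Lemma 4.** *For small $T$ and $\delta$, every characteristic meeting $K_7$ exists on $[0,T]$, has diameter at most $d$, and satisfies*
$$|V(t)-V(t')|\le|t-t'|^{1-4\eta}.\tag{3.2}$$
*For every interval $I\subset[0,T]$,*
$$\Big|\int_I\mathsf F(V)G_\lambda(t,Y)\,dt\Big|\lesssim\delta\big(\lambda^{-1+4\eta}+|I|\lambda^{-1/2+4\eta}\big).\tag{3.3}$$

*Proof.* Assume (3.2) on an interval containing the meeting time. For small $T$, the curve then has diameter at most $d/2$ on that interval. We prove (3.3) there. It suffices to treat $\lambda\ge2$ and $|I|\le\lambda^{-1/2}$.

Fix $t_0\in I$. On $I$ we have $|V-V(t_0)|\le\lambda^{-1/2+2\eta}$. By (3.1), replacing $\mathsf F(V)$ with $\mathsf F(V(t_0))$ costs $O(\delta\lambda^{-1+3\eta})$.

Put $\Xi=\Pi_\iota P_{\lambda\nu}G$ and $H=(\nu\cdot\nabla)^{-1}\Xi$. The symbol rules and the definition of $\mathcal B_N$ give
$$|\Xi|+\lambda|H|\lesssim\delta\lambda^{-1/2+\eta},\qquad|\nu^\perp\cdot\nabla H|+|(\partial_t+\iota\nu\cdot\nabla)H|\lesssim\delta\lambda^{-1+\eta}.$$
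With $q_\nu=\nu\cdot\bar V(t_0)-\iota$, it follows that
$$\tfrac d{dt}H(t,Y)=q_\nu\,\Xi(t,Y)+O(\delta\lambda^{-1+3\eta}).$$
Integrating this, and also using the trivial bound on $\Xi$, we get
$$\Big|\int_I\Xi(t,Y)\,dt\Big|\lesssim\frac{\delta\lambda^{-1+3\eta}}{1+\lambda^{1/2}|q_\nu|}.$$
Since $|\bar V|\ge1.4>|\iota|$, the zeros of $\nu\mapsto q_\nu$ on the circle are uniformly simple. Summing over $\nu$ therefore costs a factor $O(\log\lambda)$. This proves (3.3).

For an interval of length $u$, use (3.1) when $\lambda\le1/u$ and (3.3) otherwise. The increment of $V$ is at most $Cu+C\delta u^{1-4\eta}\le\frac12u^{1-4\eta}$. Since $V$ is $C^1$, a continuity argument closes the assumption. ∎

Define the continuous function
$$\mathcal G(t_*,y_*)=\max_\lambda\ \lambda^{1/20}\max\big\{|G_\lambda(t,y)|:\ t\in[0,T],\ |(t,y)-(t_*,y_*)|\le3\lambda^{-19/20}\big\}.$$

**Lemma 5.** *There is $M=M(T)\ge1$ with the following properties.*

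*(a) For each $t_*$, $\mathcal G(t_*,\cdot)\le M\delta$ on at least half of the disc $B(y^0,d/8)$.*

*(b) Call $(t_*,y_*)$ quiet if $\mathcal G(t_*,y_*)\le2M\delta$. Suppose a characteristic passes through $(y_*,w_*)\in K_7$ at time $t_*$, with $(t_*,y_*)$ quiet. Set*
$$V^\flat(t)=w_*+\int_{t_*}^t\big[(S+F^W)(t',Y,V)+\mathsf F(w_*)G(t_*,y_*)\big]dt'.$$
*Then $|G(t_*,y_*)|\lesssim M\delta$ and*
$$|V(t)-V^\flat(t)|\lesssim M\delta\,|t-t_*|^{1.04}.\tag{3.4}$$

*Proof.* (a) Suppose the $\lambda$-th term of $\mathcal G(t_*,y_*)$ exceeds $M\delta$. By (3.1), $|G_\lambda|\ge\frac12M\delta\lambda^{-1/20}$ on the intersection of the time strip with a ball of radius $c\lambda^{-21/20-\eta}$. Hence the integral of $|G_\lambda|^2$ within distance $4\lambda^{-19/20}$ of $(t_*,y_*)$ is at least $cTM^2\delta^2\lambda^{-65/20-3\eta}$.

By Lemma 3 on unit discs, the integral of this quantity over $y_*\in B(y^0,d/8)$ is $O(\delta^2\lambda^{-57/20}\lambda^{-1/2+2\eta})$. So the exceptional $y_*$ have measure $O(T^{-1}M^{-2}\lambda^{-1/10+5\eta})$. Sum over $\lambda$ and take $M$ large.

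(b) The bound on $G(t_*,y_*)$ follows by summing over $\lambda$. Put $u=|t-t_*|$ and $\lambda_1=u^{-20/19}$. For $\lambda\le\lambda_1$ the curve stays in the ball defining $\mathcal G$, so
$$|G_\lambda(t',Y)-G_\lambda(t_*,y_*)|\lesssim M\delta\min(\lambda^{-1/20},\lambda^{1+\eta}u).$$
These terms sum to $O(M\delta u^{0.04})$. Freezing $\mathsf F(V)$ in this range costs $O(M\delta u^{2-4\eta})$ after time integration. By (3.3), the frequencies $\lambda>\lambda_1$ contribute to $V-V^\flat$ at most
$$CM\delta\big(\lambda_1^{-1+4\eta}+u\lambda_1^{-1/2+4\eta}+u\lambda_1^{-1/20}\big)\lesssim M\delta u^{1.04}.\qquad∎$$

We now fix $\delta$ so that $M\delta$ is small. For small $\varepsilon$, in the setting of (b), (2.3) and (3.4) give
$$\dot V^\flat(t)=\mathbf g(t_*,y_*,w_*)+O(|t-t_*|^s),\qquad0.9\le\dot V_1^\flat\le1.1,\tag{3.5}$$
$$\frac12\le\frac{V_1(t)-V_1(t_*)}{t-t_*}\le2\qquad(t\in[0,T],\ t\ne t_*).\tag{3.6}$$

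## 4. The cascade of kicks

Let $\ell=\kappa_{N+1}$, and fix a probability density $\phi\in C_c^\infty(0,1)$. Take a quiet point $(t_*,y_*)$ and $w_*=(1,w_2,w_3)$ with $(y_*,w_*)\in K_1$. Put $\varsigma=-\operatorname{sign}w_2$.

Let $(Y^\zeta,V^\zeta)$ be the characteristic through $(y_*,w_*+\ell\zeta e_1)$ at time $t_*$, parametrized by $t=t_*+\varsigma u$ with $u\ge0$. We regard $\zeta\in[0,1]$ as random with density $\phi$.

**Proposition 6.** *If $j_0\le m\le N$, $5\tau_m\le u_*\le10\tau_m$ and $t_*+\varsigma u_*\in[0,T]$, then*
$$\operatorname{Var}V_1^\zeta(u_*)\ge\kappa_m^2.$$

The initial spread $\ell$ tends to zero as $N\to\infty$, but this lower bound does not.

*Proof.* All intervals below are intersected with $[0,u_*]$. Along the curve, set
$$I_j(u)=\varsigma\int_0^uF_j\,du',\qquad\Omega_j=\varsigma(n_j\cdot\bar V-1).$$
Then $d\theta_j/du=k_j\Omega_j$.

**Step 1: away from resonance.** Suppose $\theta'=k\Omega$ and $|\Omega|\ge\omega$ on an interval $I$, where $\omega\le1$ and $a,\Omega$ are bounded in $C^{1-4\eta}$. Then
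$$\Big|\int_Iae^{\mathrm i\theta}\Big|\lesssim(k\omega)^{-1}+|I|\,\omega^{-1}(k\omega)^{-1+4\eta}.$$
To see this, split $I$ into full periods of $\theta$ and one remainder, each of length $O(1/(k\omega))$. On a full period starting at $u_0$ we have $\int\Omega e^{\mathrm i\theta}=0$. We may therefore replace $a$ by $a-a(u_0)\Omega/\Omega(u_0)$, which is $O(\omega^{-1}(k\omega)^{-1+4\eta})$.

By (3.6), $|\Omega_j|\ge\tau_j/2$ for $u\le\tau_j/10$, and $\Omega_j\ge u/4$ for $u\ge10\tau_j$. Apply the estimate using (3.2), with dyadic intervals in the second range. For $j_0\le j\le N$, every increment of $I_j$ within $[0,\tau_j/10]$ or within $[10\tau_j,u_*]$ is
$$O\big(k_j^{-s}(k_j\tau_j)^{-1+4\eta}\big)=O\big(k_j^{-1/2-1.9s}\big).\tag{4.1}$$

**Step 2: one resonance.** Let $g=\mathbf g_1(t_*,y_*,w_*)\in[0.9,1.1]$, and let $r_*$ be the first coordinate of $y_*$. For $m\le j\le N$ define
$$c_*=w_3\sqrt{\frac{2\pi}{gr_*}},\qquad u_j=\frac{|w_2|\tau_j}g,\qquad\mathcal W_j=\{u:|u-u_j|\le\tau_jk_j^{-s/3}\}.$$
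These do not depend on $\zeta$. Put $\vartheta_j(\zeta)=\frac\pi4+\min_{\mathcal W_j}\theta_j$. We claim that $|I_j|\lesssim\kappa_j$ everywhere, and that for $u\notin\mathcal W_j$,
$$I_j(u)=\mathbf 1_{u>u_j}\,\varsigma c_*\kappa_j\cos\vartheta_j\;e_1+O(\kappa_jk_j^{-s/10}).\tag{4.2}$$

By (4.1) we may assume $u\le10\tau_j$. Write $k=k_j$ and $\tau=\tau_j$. The vector multiplying $k^{-s}\cos\theta_j$ in $F_j$ is $r_*^{-1/2}w_3e_1+O(\tau^{1-4\eta})$.

Define $\Omega^\flat$ like $\Omega_j$, with $V^\flat$ in place of $V$, and let $\theta^\flat=\theta_j(0)+k\int_0^u\Omega^\flat$. By (3.4),
$$|\theta_j-\theta^\flat|\lesssim k\tau^{2.04}\le k^{-10s}.$$
Freezing the vector and replacing $\theta_j$ by $\theta^\flat$ thus changes $I_j$ by $O(\kappa_jk^{-s})$.

By (3.5), and since $\ell\le\tau^{1+s}$,
$$\Omega^\flat(0)=-|w_2|\tau+O(\tau^{1+s}),\qquad(\Omega^\flat)'=g+O(\tau^s).$$
So $\theta^\flat$ is strictly convex, with minimum at $u^\flat=u_j+O(\tau^{1+s})$. Let $\varrho=k^{-1/2+s/8}$. By (2.2), the interval $|u-u^\flat|\le\varrho$ lies in $\mathcal W_j$. In particular, $\vartheta_j=\frac\pi4+\theta^\flat(u^\flat)+O(k^{-10s})$.

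Outside this interval, van der Corput's first derivative test bounds $\int e^{\mathrm i\theta^\flat}$ by $C/(k\varrho)=Ck^{-1/2-s/8}$. Inside it, replacing $\theta^\flat$ by $\theta^\flat(u^\flat)+\frac12kg(u-u^\flat)^2$ changes the integral by at most
$$Ck\varrho^3\tau^s\le k^{-1/2-s/8+s^2+o(1)}\le k^{-1/2-s/10}.$$
Partial Fresnel integrals are $O(k^{-1/2})$, and
$$\int_{-\varrho}^\varrho e^{\mathrm ikgx^2/2}dx=\sqrt{\frac{2\pi}{kg}}\,e^{\mathrm i\pi/4}+O\Big(\frac1{k\varrho}\Big).$$
The claim follows.

**Step 3: lower frequencies do not separate the curves.** Let $\Delta$ denote the value at $\zeta$ minus the value at $\zeta=0$. Fix $m\le j\le N$, and let $D_j=\sup_{u\le10\tau_j}|\Delta V|$. For $u\le10\tau_j$, (3.2) and (3.4) give
$$\Delta V=\ell\zeta e_1+\sum_{i=j_0}^N\Delta I_i+O(\tau_j^{1.04}+\ell\tau_j).$$
The error is $O(\kappa_jk_j^{-s})$. Split the indices $i<j$ into two groups.

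If $k_i\ge k_j^{1-3s/2}$, apply (4.1), noting that $10\tau_j\le\tau_i/10$. These terms total $O(\kappa_jk_j^{-s/10})$, because $(1-\frac32s)(\frac12+1.9s)\ge\frac12+1.1s$.

Otherwise use $|\Delta F_i|\lesssim k_i^{1-s}|\Delta Y|+k_i^{-s}|\Delta V|$ and $|\Delta Y|\le10\tau_jD_j$. These terms total at most
$$C\big(k_j^{(1-s)(1-3s/2)}\tau_j^2+\tau_j\big)D_j\le k_j^{-s/3}D_j.$$

Since $\sum_{i\ge j}|I_i|\lesssim\kappa_j$, absorption gives $D_j\lesssim\kappa_j$. Therefore
$$\Delta V=\ell\zeta e_1+\sum_{i=j}^N\Delta I_i+O(\kappa_jk_j^{-s/10})\qquad(u\le10\tau_j).\tag{4.3}$$

**Step 4: a recursion for the phases.** We have
$$\Delta\theta_j(u)=\varsigma k_j\int_0^un_j\cdot\Delta\bar V.$$
Take $u\in\mathcal W_j$ and insert (4.3) and (4.2). The term $I_j$ is $O(\kappa_jk_j^{-s/10})$ before $\mathcal W_j$, and is $O(\kappa_j)$ on $\mathcal W_j$. Its integral is therefore $O(\tau_j\kappa_jk_j^{-s/10})$. For $j<N$ the main term comes from $I_{j+1}$:
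$$\Delta\theta_j(u)=c_*k_j\kappa_{j+1}u_j\,\Delta\cos\vartheta_{j+1}+O\big(k_j\tau_j\kappa_jk_j^{-s/10}+k_j\tau_j\kappa_{j+2}+k_j\tau_{j+1}\kappa_{j+1}\big).$$
By (2.2) the error is $O(e^{-j^2})$. For $j=N$ the main term is $\varsigma k_N\ell u_N\zeta$, with error $O(e^{-N^2})$.

The number $\Delta\vartheta_j$ lies between the extreme values of $\Delta\theta_j$ on $\mathcal W_j$. Put $\Lambda_j=j^4|w_2|/g$. Then, for constants $\omega_j$ independent of $\zeta$,
$$
\begin{aligned}
\vartheta_N&=\omega_N+\varsigma\Lambda_N\zeta+O(e^{-N^2}),\\
\vartheta_j&=\omega_j+c_*\Lambda_j\cos\vartheta_{j+1}+O(e^{-j^2})\qquad(m\le j<N).
\end{aligned}\tag{4.4}
$$

**Step 5: equidistribution.** Let $\hat\vartheta_j$ solve (4.4) without the errors. Then
$$|\vartheta_m-\hat\vartheta_m|\lesssim\sum_{j\ge m}e^{-j^2}(Cj^4)^j,$$
which tends to $0$ as $m\to\infty$.

If a real random variable $X$ has density $p$, the total variation distance between $\omega+\Lambda X\bmod2\pi$ and the uniform law is at most
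$$\sup_{|h|\le2\pi/|\Lambda|}\|p(\cdot+h)-p\|_1.$$
Indeed, adding an independent uniform variable on $[0,2\pi]$ makes the law exactly uniform modulo $2\pi$.

This bound is $O(|\Lambda|^{-1})$ for $p=\phi$. It is $O(|\Lambda|^{-1/2})$ for the density $\pi^{-1}(1-x^2)^{-1/2}$ of the cosine of a uniform angle. Measurable maps do not increase total variation. By downward induction, $\hat\vartheta_m\bmod2\pi$ is within $C\sum_{j\ge m}j^{-2}$ of uniform. Hence $\operatorname{Var}\cos\vartheta_m\to\frac12$ as $m\to\infty$, uniformly in all other parameters.

Finally, (4.2) and (4.3) give
$$V_1^\zeta(u_*)=\text{const}+\varsigma c_*\kappa_m\cos\vartheta_m+o(\kappa_m).$$
Since $c_*^2>4$, the proposition follows for large $j_0$. ∎

## 5. The field radiated by the particles

Take $b\in C_c^\infty(\mathbb R^2)$ equal to $1/r$ on $B(y^0,\frac12)$. The next lemma is a sectorwise $L^\infty$ version of the velocity averaging argument in [DL].

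**Lemma 7.** *Let $f,Q$ be continuous and supported in $[0,T]\times K_6$, with $Lf=Q$ and $|f|+\int|Q|\,dw\lesssim\varepsilon$. Let $\tilde G$ solve*
$$\partial_t\tilde G=(\mathcal A+b\,\mathcal C)\tilde G-\Big(\int wf\,dw+\sum_{j=j_0}^NR_j,\ 0\Big),\qquad\tilde G(0)=0.\tag{5.1}$$
*Then $\|\tilde G\|_{L^\infty_tX}+\|(\partial_t-\mathcal A)\tilde G\|_{L^\infty_tX_0}\lesssim\varepsilon$.*

*Proof.* We first show
$$\Big\|\int_0^te^{(t-t')\mathcal A}\Pi_\iota P_{\lambda\nu}(J,0)\,dt'\Big\|_\infty\lesssim\varepsilon\lambda^{-1/2+\eta}.\tag{5.2}$$
Let $m_\tau$ be a matrix entry of the symbol of $e^{-\mathrm i\iota\tau(|D|-\nu\cdot D)}\Pi_\iota P_{\lambda\nu}$, and let $\tilde m_\tau=m_\tau/(\mathrm i\nu\cdot\xi)$. Then $m$, $\lambda\tilde m$ and $\lambda\partial_\tau\tilde m$ are sector symbols. Fix $(t,y)$ and write
$$[m,f](t',w)=\big(m_{t-t'}(D)f(t',\cdot,w)\big)\big(y-\iota(t-t')\nu\big).$$
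We must bound $\int_0^t\int w\,[m,f]\,dw\,dt'$.

The equation for $f$ reads
$$(\partial_t+\bar w\cdot\nabla_y)f=-\operatorname{div}_w(\mathbf gf)+Q',\qquad Q'=Q-w_1f/r.$$
With $q=\nu\cdot\bar w-\iota$, it gives
$$q\,[m,f]=-\partial_{t'}[\tilde m,f]-\operatorname{div}_w[\tilde m,\mathbf gf]+[\tilde m,Q']+O(\varepsilon\lambda^{-1/2}).\tag{5.3}$$
The last term collects the $\nu^\perp$ derivative and $\partial_\tau\tilde m$. The weight (2.4) varies by a bounded factor on discs of radius $1/\lambda$. Lemma 3 therefore gives $|[\tilde m,\mathbf gf]|\lesssim\varepsilon\lambda^{-1+\eta}$.

Now split
$$1=\frac1{1+\lambda q^2}+q\,\Theta(q),\qquad\Theta(q)=\frac q{q^2+\lambda^{-1}}.$$
The first part contributes $O(\varepsilon\lambda^{-1/2})$. On the bounded velocity support,
$$\|\Theta\|_{L^1_w}\lesssim\log\lambda,\qquad\|\Theta\|_\infty+\|\nabla_w(w\Theta)\|_{L^1_w}\lesssim\lambda^{1/2}.$$
Use (5.3) in the second part, and integrate by parts in $t'$ and $w$. The four terms contribute at most $C\varepsilon$ times
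$$\lambda^{-1}\log\lambda,\qquad\lambda^{-1/2+\eta},\qquad\lambda^{-1/2},\qquad\lambda^{-1/2}\log\lambda.$$
This proves (5.2).

The operator $e^{t\mathcal A}$ is bounded on $X$ for $|t|\le1$. On sectors this follows from the symbol rules. At low frequency it follows because its symbol is smooth. Also $\|P_1J\|_\infty\lesssim\varepsilon$ and $\|\sum R_j\|_X\lesssim\|\sum R_j\|_{C^1}\lesssim\varepsilon$.

Multiplication by $b$ is bounded on $X$. By Fourier inversion, it suffices to check
$$\|e^{\mathrm i\xi_0\cdot y}H\|_X\lesssim\langle\xi_0\rangle^2\|H\|_X.$$
If $|\xi_0|\le\lambda^{1/2}/10$, a $\lambda$-piece shifted by $\xi_0$ meets $O(1)$ pieces, all of comparable frequency. Otherwise $\lambda^{1/2}\lesssim|\xi_0|$. Then only frequencies $O(\langle\xi_0\rangle^2)$ of $H$ contribute, and their total size is $O(\langle\xi_0\rangle^{2\eta}\|H\|_X)$.

The Duhamel series for (5.1) thus converges in $L^\infty_tX$, with norm $O(\varepsilon)$. The $X_0$ bound follows from (5.1), since both $X$ and $L^\infty$ embed in $X_0$. ∎

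By finite propagation speed, $\tilde G$ is supported in $B(y^0,\frac12)$, where $b=1/r$.

## 6. Proof of Theorem 1

We add two terms to the Vlasov equation, both of which vanish in distributions as $N\to\infty$. A collision term on $K_1^+$ produces entropy. A source on $K_1^-$ selects the solution.

**Step 1: the approximate equation.** Fix $G\in\mathcal B_N$. Define
$$\mathcal Mf=\int f(t,y,1+\ell\zeta,w_2,w_3)\,\phi(\zeta)\,d\zeta,\qquad\sigma^\pm=\psi\,\chi^\pm\,\frac1\ell\,\phi\Big(\frac{w_1-1}\ell\Big),$$
where $\psi(t,y)=\min\{1,(2-\mathcal G/(M\delta))_+\}$.

The fixed smooth cutoffs $\chi^\pm(t,y,w_2,w_3)\in[0,1]$ are supported within distance $d/2$ of $(y^0,\pm1,1)$. Within distance $d/4$, $\chi^+=1$ for all $t$, and $\chi^-=1$ for $t\ge3T/4$. We also require $\chi^-=0$ for $t\le T/2$.

The operator $\mathcal M$ is an orthogonal projection in $L^2(\sigma^\pm d\mathfrak m\,dt)$. The rate $\sigma^\pm$ is supported in $K_1^\pm$ and is nonzero only at quiet points. By (3.6), along every characteristic,
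$$\int_0^T\sigma^\pm\,dt\lesssim1.\tag{6.1}$$

Fix a smooth $h_T$ supported in $K_3^-$ and equal to $w_1$ on $K_2^-$. Solve
$$Lh=0,\quad h(T)=h_T,\qquad\qquad L\tilde f=0,\quad\tilde f(0)=f_0.$$
Apply Proposition 6 on $K_1^-$ with $m=j_0$ and $u_*=T-t_*$. Together with Lemma 5(a), it gives
$$\mathcal V:=\int_0^T\!\!\int\sigma^-(h-\mathcal Mh)^2\,d\mathfrak m\,dt\ge v_0:=c\,\kappa_{j_0}^2\tau_{j_0}>0.$$

For $0<t\le T$, let $m=m(t)\ge j_0$ be the least index with $10\tau_m\le t$. Write $\|\varphi\|_t^2=\int_0^t\int\sigma^+\varphi^2\,d\mathfrak m\,dt'$. The same two results on $K_1^+$, with $u_*=t_*$, give
$$\|\tilde f-\mathcal M\tilde f\|_t^2\gtrsim\varepsilon^2\kappa_m^2\tau_m\qquad(N\ge m).\tag{6.2}$$

Let $a\in[0,a_0]$, where $a_0>0$ is chosen last, independently of $N$ and $G$. Solve
$$Lf=Q:=\sigma^+(\mathcal Mf-f)+\frac a{\mathcal V}\,\sigma^-(h-\mathcal Mh),\qquad f(0)=f_0.\tag{6.3}$$
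Picard iteration along characteristics gives a unique continuous solution, supported in $K_6$.

On $K_6^+$ use the iteration $(L+\sigma^+)f_{n+1}=\sigma^+\mathcal Mf_n$, started from $\tilde f$. It takes only convex combinations of values. Hence $0\le f\le4\varepsilon$ there, and $2\varepsilon\le f\le4\varepsilon$ on $K_1^+$.

On $K_6^-$, we have $f=\tilde f$ along characteristics that miss $K_1^-$. Along the others, (6.1) gives $|f-\varepsilon|\le Ca/v_0\le\varepsilon/2$ for small $a_0$. For such $a_0$ we also have
$$\int|Q|\,dw\lesssim\varepsilon,\qquad\int Q\,dw_1=0.\tag{6.4}$$

**Step 2: two uniform effects.** The function $h$ is supported in $K_4^-$, where $f_0=\varepsilon$. Multiplying (6.3) by $h$ and integrating gives
$$\int f(T)h_T\,d\mathfrak m=\varepsilon\int h_T\,d\mathfrak m+a.\tag{6.5}$$

On $K_6^+$ we have $L(f-\tilde f)=\sigma^+(\mathcal Mf-f)$. Cauchy–Schwarz along characteristics and (6.1) give $\|f-\tilde f\|_t\lesssim\|f-\mathcal Mf\|_t$. Since $1-\mathcal M$ is a contraction, (6.2) implies
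$$\|f-\mathcal Mf\|_t^2\ge D(t):=c\,\varepsilon^2\kappa_{m(t)}^2\tau_{m(t)}>0.$$

Let $\beta(u)=u^p$ with $1<p<\infty$, or $\beta(u)=u\log u$. Put $b_\beta=\min_{[2\varepsilon,4\varepsilon]}\beta''>0$. In every case $\beta''\le8b_\beta$ on $[\varepsilon/2,2\varepsilon]$.

The collision term changes $\int\beta(f)\,d\mathfrak m$ by
$$-\int_0^t\!\!\int\sigma^+\big(\beta'(f)-\beta'(\mathcal Mf)\big)(f-\mathcal Mf)\le-b_\beta D(t).$$
The source has zero integral in $w_1$, so in its contribution we may replace $\beta'(f)$ by $\beta'(f)-\beta'(\varepsilon)$. That contribution is at most $Cb_\beta(a/v_0)^2$, and it vanishes for $t\le T/2$. Choose $a_0$ with $C(a_0/v_0)^2\le\frac12D(T/2)$. Then, for all these $\beta$ and all $N\ge m(t)$,
$$\int\beta(f(t))\,d\mathfrak m\le\int\beta(f_0)\,d\mathfrak m-\tfrac12b_\beta D(t).\tag{6.6}$$

**Step 3: self-consistency.** Fix $a$. Map $G$ to $\sum_{\lambda\le2^N}P_\lambda\tilde G$, where $\tilde G$ solves (5.1) with $f$ from (6.3). By (6.4) and Lemma 7, this maps $\mathcal B_N$ into itself if $\varepsilon\ll\delta$.

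The map is continuous. Indeed, for fixed $N$, convergence in $\mathcal B_N$ implies uniform convergence of the relevant characteristics and locally uniform convergence of $\psi$. Hence $h$, $\mathcal V\ge v_0$ and $f$ converge uniformly, and $\tilde G$ converges in $C_tL^2$.

The Schauder–Tychonoff theorem gives a fixed point $G_N$. Denote the associated objects by $f_N$, $Q_N$ and $\tilde G_N$.

**Step 4: the limit.** By Lemma 3, $P_\lambda G_N$ is $O(\lambda^{-1/4+\eta})$ in $L^\infty_tL^2_{\rm loc}$. By (3.1), each fixed dyadic piece is uniformly Lipschitz. Along a subsequence, therefore, $G_N\to G$ in $C_tL^2_{\rm loc}$. The $\tilde G_N$ are bounded in $L^\infty_tL^2$, so $\tilde G_N-G_N\to0$ in distributions.

The $f_N$ are uniformly bounded and compactly supported. By (6.3) and (6.4), they are equicontinuous in time as distributions. Along a further subsequence, $f_N(t)\rightharpoonup f(t)$ in $L^2$, uniformly in $t$. Since $Q_N$ is supported in $1\le w_1\le1+\ell$, (6.4) gives
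$$|\langle Q_N,\varphi\rangle|\lesssim\ell\,\|\partial_{w_1}\varphi\|_\infty\to0.$$

The wave series converges uniformly. Thus $f$ and $U=U^c+\sum_{j\ge j_0}W_j+G$ solve (2.1). Both $f$ and $U-U^c$ are supported away from the axis, so the evolution equations in (1.1) hold on $\mathbb R^3$. The divergence constraints hold initially and are propagated, because $\partial_t\rho+\operatorname{div}J=0$.

The initial field $U^c+\sum W_j(0)$ does not depend on $a$. It belongs to $C^s$ and is $O(\varepsilon)$ in $L^2\cap L^\infty$.

Since $f$ is bounded with compact support, we may test its equation with $1$ and $|v|^2/2$. Also $J\in L^\infty_tL^2$, so the Maxwell energy identity holds. This gives property 1.

Inequality (6.6) passes to the limit by convexity. This gives property 2 on $(0,T]$, and letting $p\to\infty$ gives the $L^\infty$ inequality. Continue the solution from time $T$ by the DiPerna–Lions existence theorem. The strict $L^p$ inequalities persist.

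Identity (6.5) also passes to the limit. Different values of $a\in[0,a_0]$ therefore give different $f(T)$.

Finally, suppose $f^2$ solved the Vlasov equation on some $(0,t)$. Then $\|f(\cdot)\|_2$ would be almost everywhere constant there, and by property 2 this constant would be less than $\|f_0\|_2$. That contradicts weak lower semicontinuity at time $0$. ∎

## 7. Proof of Theorem 2

Relativistic particles never resonate with light waves. This fact underlies [GS, BGP, JM]. We use it to remove the rough part of the force by a change of variables, and then compare trajectories with maximal functions, as in [CDL].

Fix any $T>0$ and a Borel representative of $U=(E,B)$. Write $z=(x,v)$, $F=\mathsf F(\hat v)U$ and $\mathbf b=(\hat v,F)$.

We use Ambrosio's superposition principle [AC] in the following form. Let $\mu_t$ be a weakly continuous family of nonnegative measures of bounded mass that solves $\partial_t\mu+\operatorname{div}(\mathbf b\mu)=0$, with
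$$\int_0^T\!\!\int\frac{|\mathbf b|}{1+|z|}\,d\mu_t\,dt<\infty.$$
Then $\mu_t=(\mathrm{ev}_t)_\#\pi$ for a finite measure $\pi$ on absolutely continuous integral curves of $\mathbf b$. Here $\mathrm{ev}_t$ is evaluation at time $t$.

Splitting velocity integrals at a radius and optimizing gives
$$\rho+|J|\lesssim\Big(\int\gamma f\,dv\Big)^{3/4},\qquad\int\frac f\gamma\,dv\lesssim\Big(\int\gamma f\,dv\Big)^{1/2},$$
with constants depending on $\|f\|_\infty$. Thus $\rho,J\in L^\infty_tL^{4/3}$. Since $U\in L^\infty_tL^2$, the second bound shows that the principle applies to $f$. Let $\pi$ be a resulting measure.

**Step 1: decomposition of the force.** Extend $U$ to $t<0$ by the source-free evolution, with $J=0$ and $\rho=\rho_0$ there. Then
$$(\partial_t^2-\Delta)U=(-\nabla\rho-\partial_tJ,\ \operatorname{curl}J)\quad\text{on }\mathbb R^4.$$
Fix an integer $R$, on which constants may now depend. Take $\chi\in C_c^\infty(\mathbb R^4)$ equal to $1$ near $[0,T]\times\overline{B_R}$. Then $\chi U\in L^2\cap L^{4/3}$ and $(\partial_t^2-\Delta)(\chi U)\in W^{-1,4/3}$.

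Choose $\sup_{|v|\le R}|\hat v|<c_1<c_2<1$. Let $m(\omega,\xi)$ be a smooth even symbol that vanishes near the origin and on $\{|\omega|\le c_1|\xi|\}$. Outside the unit ball, let it be $0$-homogeneous and equal to $1$ on $\{|\omega|\ge c_2|\xi|\}$.

At high frequency, the wave operator is elliptic on the support of $1-m$. Mikhlin's theorem gives
$$U^e:=(1-m(D))(\chi U)\in W^{1,4/3}(\mathbb R^4).$$
On the support of $m$, we have $|\omega+\hat v\cdot\xi|\gtrsim1+|\omega|+|\xi|$ for $|v|\le R$. Set
$$\Psi(t,x,v)=\mathsf F(\hat v)\Big[\frac{m}{\mathrm i(\omega+\hat v\cdot\xi)}\Big](D)(\chi U).$$
By Plancherel, $\Psi\in H^1(\mathbb R^4;\mathcal H)$, where $\mathcal H=H^3(B_R)\subset C^1(\overline{B_R})$. For almost every $(t,x)\in[0,T]\times B_R$ and all $|v|\le R$,
$$F=(\partial_t+\hat v\cdot\nabla_x)\Psi+\mathsf F(\hat v)U^e.\tag{7.1}$$

Choose smooth $\Psi^n$ with $\sum_n\|\Psi^n-\Psi\|_{H^1}<\infty$. There is a Borel function $g=g_R\in L^2_{\rm loc}(\mathbb R^4)$, with values in $[1,\infty]$, such that
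$$|U|+\|\nabla_{t,x}\Psi\|_{\mathcal H}+\sum_n\big(\|\Psi^n-\Psi\|_{\mathcal H}+\|\nabla_{t,x}(\Psi^n-\Psi)\|_{\mathcal H}\big)\le g$$
and
$$
\begin{aligned}
\|\Psi(t,x)-\Psi(t,x')\|_{\mathcal H}&\le|x-x'|\,\big(g(t,x)+g(t,x')\big),\\
|U^e(t,x)-U^e(t,x')|&\le|x-x'|\,\big(g(t,x)^2+g(t,x')^2\big).
\end{aligned}\tag{7.2}
$$
Here (7.2) is the standard pointwise Sobolev inequality. It uses the spatial maximal functions of $\|\nabla\Psi\|_{\mathcal H}$ and $|\nabla U^e|$, which lie in $L^2$ and $L^{4/3}\subset L^1_{\rm loc}$ respectively. We set $g=\infty$ on all exceptional null sets, including that of (7.1).

Call a curve $Z=(X,V)$ *regular* if
$$\int_0^Tg_R(t,X)^2\,\mathbf 1_{|Z|<R}\,dt<\infty\quad\text{for every }R.$$
By Fubini, any measure on curves whose time marginals have uniformly bounded densities is concentrated on regular curves.

**Step 2: regular integral curves that meet coincide.** Let $Z_1,Z_2$ be regular integral curves of $\mathbf b$ on a compact interval on which $|Z_i|<R$. Suppose $Z_1(t_0)=Z_2(t_0)$. Put $\mathsf g=g(t,X_1)+g(t,X_2)\in L^2_t$.

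Pass to the limit in the chain rule for $\Psi^n(t,X_i(t))$ by dominated convergence. It follows that $\Psi(t,X_i(t),\cdot)$ agrees almost everywhere with an absolutely continuous $\mathcal H$-valued function $\Psi_i$, and that
$$\dot\Psi_i=(\partial_t+\hat V_i\cdot\nabla_x)\Psi(t,X_i,\cdot).$$
By (7.2), $\|\Psi_1-\Psi_2\|_{\mathcal H}\le2|t-t_0|\,\mathsf g$ almost everywhere. Since $\mathsf g$ is integrable, continuity forces $\Psi_1(t_0)=\Psi_2(t_0)$.

Define
$$q=V_1-V_2-(\Psi_1-\Psi_2)(V_1).$$
Then $q(t_0)=0$, and (7.1) gives
$$
\begin{aligned}
\dot q={}&F(t,X_2,V_1)-F(t,X_2,V_2)+\mathsf F(\hat V_1)\big(U^e(t,X_1)-U^e(t,X_2)\big)\\
&+(\hat V_2-\hat V_1)\cdot\nabla_x\Psi(t,X_2,V_1)-\dot V_1\cdot\nabla_v(\Psi_1-\Psi_2)(V_1).
\end{aligned}
$$
Since $|\dot V_1|\lesssim\mathsf g$, we obtain
$$|\dot q|\lesssim\mathsf g|V_1-V_2|+\mathsf g^2|X_1-X_2|,\qquad|V_1-V_2|\lesssim|q|+\mathsf g|X_1-X_2|.$$
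Therefore
$$\Big|\frac d{dt}\big(|q|+|X_1-X_2|\big)\Big|\lesssim\mathsf g^2\big(|q|+|X_1-X_2|\big).$$
Gronwall's lemma gives $Z_1=Z_2$. In particular, each $\mathrm{ev}_t$ is injective on the regular integral curves.

**Step 3: $f$ is constant along the curves.** Fix $t_1,t_2\in[0,T]$ and $c>0$. Let $A$ be a compact set of regular integral curves on which $f(t_1,Z(t_1))\le c$. Choose $R$ so that they all stay in $|z|<R$. Then $(\mathrm{ev}_{t_1})_\#(\pi|_A)$ has a density $u_1\le c$.

Take $\varphi\in C_c^\infty(\mathbb R^3)$ equal to $1$ on $B_R$, and set
$$\tilde F=\operatorname{curl}_v\big[\varphi(v)\big(\tfrac12E\times v+\gamma B\big)\big].$$
This field is divergence-free in $v$, belongs to $L^\infty_tL^2_{x,v}$, and equals $F$ for $|v|<R$. Mollify $U$, transport $u_1$ from time $t_1$, and pass to a weak limit. This gives a weakly continuous solution $u$ of the continuity equation for $(\hat v,\tilde F)$, bounded in $L^1$, with $u(t_1)=u_1$ and $0\le u\le c$.

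Let $\tilde\pi$ be a superposition measure for $u$. Almost every curve of $\tilde\pi$ is regular, meets a curve of $A$ at time $t_1$, and is an integral curve of $\mathbf b$ while in $|z|<R$. By Step 2 and continuation, it equals that curve of $A$. So $\tilde\pi$ and $\pi|_A$ are both concentrated on $A$ and have the same marginal at $t_1$. By injectivity they are equal.

Using injectivity of $\mathrm{ev}_{t_2}$, we get
$$\mathbf 1_{\mathrm{ev}_{t_2}(A)}\,f(t_2)\,dz=(\mathrm{ev}_{t_2})_\#(\pi|_A)=u(t_2)\,dz\le c\,dz.$$
Hence $f(t_2,Z(t_2))\le c$ for $\pi$-almost every $Z\in A$. Use inner regularity of $\pi$, let $c$ range over the positive rationals, and exchange $t_1$ and $t_2$. For every $t$, this gives
$$f(t,Z(t))=f_0(Z(0))>0\qquad\text{for }\pi\text{-almost every }Z.$$

**Step 4: conclusion.** If $\beta(0)=0$, and $\beta$ is either $C^1$ or nonnegative and Borel, Step 3 gives
$$\beta(f(t))\,dz=(\mathrm{ev}_t)_\#\Big(\frac{\beta(f_0)}{f_0}(Z(0))\;\pi\Big).$$
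The total mass of the right side does not depend on $t$. For $\beta\in C^1$ the weight is bounded, so the right side is a superposition of integral curves and solves the Vlasov equation. Constants also solve it, since $\operatorname{div}\mathbf b=0$. ∎
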